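\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemme}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Stability of spiral waves]{Stability of spiral waves for the
complex Ginzburg-Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vortices of the complex Ginzburg-Landau equation in the plane
turn into spiral waves when the linear and nonlinear dispersion
coefficients differ. We prove that the one-armed spiral is
spectrally and nonlinearly stable when this difference is small, as
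predicted by Hagan. The perturbations are only assumed to be small
in $L^\infty$. The solution stays uniformly close to the spiral for
all time, and converges exponentially fast to a shifted spiral
inside an expanding cone.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the long time behaviour of a vortex for the
complex Ginzburg-Landau equation
\begin{equation}
\partial_t A=A+(1+ib)\Delta A-(1+ic)|A|^2A, \tag{CGL}
\end{equation}
where $A:\R_+\times\R^2\to\C$ and $b,c$ are real. This is the normal
form of an extended system near a Hopf bifurcation (see
\cite{ArKr}). The nature of its vortices is decided by the twist
parameter
\[
q=\frac{c-b}{1+bc}.
\]

When $q=0$, (CGL) is a Gross-Pitaevskii equation with damping, up to
changes of gauge and scale. The motion law of its vortices was
derived by Miot \cite{Mi} in the plane and by Kurzke, Melcher, Moser
and Spirn \cite{KMMS} in bounded domains; see \cite{BJS,DJM} for the
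undamped equation. These works rest on the Ginzburg-Landau energy
and on the minimality of the degree one vortex $V=f_0(r)e^{i\theta}$,
which solves $\Delta V+(1-|V|^2)V=0$.

When $q\neq0$ the energy is no longer monotone. A vortex then emits
a wave, and the level lines of its phase form a rotating Archimedean
spiral. The existence of such solutions goes back to Greenberg
\cite{Gr} and to Kopell and Howard \cite{KH}. In 1982, Hagan
\cite{Ha} found by formal asymptotics that the emitted wavenumber is
exponentially small in $1/|q|$, and that the one-armed spiral should
be stable for small $|q|$. His formula for the wavenumber was proved
by Aguareles, Baldom\'a and Seara \cite{ABS}. Stability is taken for
granted in the formal theory of spiral motion \cite{ACW,ArKr}.

The linear theory of spiral waves has been developed by Sandstede
and Scheel \cite{SS}. Under spectral assumptions, nonlinear
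stability is known for localized rotating patterns, which emit no
wave \cite{BL}, and for sources in one space dimension \cite{BNSZ}.
The stability of one-dimensional periodic waves under bounded
perturbations is studied in \cite{HRS,dR}. We are not aware of an
earlier proof of nonlinear stability for an Archimedean spiral wave
in the plane, for any equation. We give one here for (CGL) with
small twist, without any spectral assumption.

\subsection{Spiral waves}

By complex conjugation we may assume $q>0$. Given a small $k>0$, set
$q'=q(1-k^2)$ and
\[
A(t,x)=\sqrt{\frac{1-bq}{1-bq'}}\;e^{-i\omega t}\,
u\Big(\frac{t}{1-bq'},\frac{x}{\sqrt{1-bq'}}\Big),\qquad
\omega=\frac{b+q'}{1-bq'}.
\]
Since $(1+ib)(1+iq)=(1-bq)(1+ic)$, equation (CGL) becomes
\begin{equation}\label{eq}
\partial_tu=(1+ib)\big(\Delta u+(1-|u|^2)u+iq(1-k^2-|u|^2)u\big).
\end{equation}
A one-armed spiral is an equivariant stationary solution of
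\eqref{eq} of degree one. The number $k$ is one of the unknowns.

\begin{thm}\label{thm:exist}
For every small $q>0$ there exist $k$, comparable to
$q^{-1}e^{-\pi/2q}$, and a smooth stationary solution
$U=f(r)e^{i(\theta+\psi(r))}$ of \eqref{eq} such that
$f(0)=\psi(0)=0$, $f>0$ on $(0,\infty)$, and
\[
f(r)\to\sqrt{1-k^2},\qquad \psi'(r)\to-k\qquad\text{as }r\to\infty.
\]
\end{thm}

Theorem \ref{thm:exist} is not new. We prove it in the Appendix
because we need estimates on $U$ which are uniform in $q$. From now
on, $U$ is the solution constructed there.

\subsection{Statement of the result}

We write $j(u)=\im(\bar u\nabla u)$ and denote by $B(R)$ the disc of
radius $R$ centered at the origin.

\begin{thm}\label{thm:main}
For each $b\in\R$ there exists $q_0>0$ such that, for every
$q\in(0,q_0)$, there are positive constants $\eps_0,\sigma,\delta,C$
with the following property. If
\[
\eps:=\|u_0-U\|_{L^\infty(\R^2)}\le\eps_0,
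\]
then the solution $u$ of \eqref{eq} with initial value $u_0$ is
global and
\begin{equation}\label{main1}
\|u(t)-U\|_{L^\infty(\R^2)}\le C\eps,\qquad\forall t\ge0.
\end{equation}
Moreover, there is a shifted spiral
$U_\infty=e^{i\gamma}U(\cdot-\xi)$, with $|\gamma|+|\xi|\le C\eps$,
such that for all $t\ge1$
\begin{gather}
\|u(t)-U_\infty\|_{L^\infty(B(\sigma t))}\le C\eps\, e^{-\delta t},
\label{main2}\\
\big\||u(t)|-|U_\infty|\big\|_{L^\infty(\R^2)}
+\|j(u(t))-j(U_\infty)\|_{L^\infty(\R^2)}\le C\eps\, t^{-1/2}.
\label{main3}
\end{gather}
For $t\ge1$ the map $u(t)$ has exactly one zero, and this zero
converges exponentially fast to $\xi$.
\end{thm}

There are two obstacles. First, the limit $q\to0$ is singular. The
linearization at $V$ has essential spectrum up to $0$, and the twist
has an effect of order one at distances of order $e^{\pi/2q}$.
Unstable eigenvalues must therefore be excluded at every scale down
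to $e^{-\pi/q}$ and below. This is done in Sections
\ref{sec:coer} and \ref{sec:spec}. Second, a displacement of the
core launches a circular front in the phase, which does not decay
and on which the quadratic terms are critical. In Section
\ref{sec:proof} we control it by a maximum principle which holds up
to errors integrable in time.

\section{Evolution formula for perturbations of $U$}

\subsection{Notations}

We identify $\R^2$ and $\C$ and write $w^\perp=iw$. We set
\begin{gather*}
v=\psi',\qquad K=\nabla(\theta+\psi),\qquad H=\nabla U/U,\qquad
P=1-f^2-v^2,\\
\chi=e^{q\psi},\qquad\mu=\chi^2f^2,\qquad L=\frac1{qk},\qquad
\rho(r)=\min(1+r,L),\\
\Delta_f=f^{-2}\dv(f^2\nabla\,\cdot),\qquad
\Delta_\mu=\mu^{-1}\dv(\mu\nabla\,\cdot)=\Delta_f+2qv\,\partial_r .
\end{gather*}
The function $\chi$ is the Cole-Hopf transform of the phase, as in
\cite{Ha}. The stationary equation for $U$ is equivalent to
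\begin{equation}\label{profile}
\Delta f-\frac f{r^2}+Pf=0,\qquad
\Delta_f\chi+\Big(q^2P-\frac1{L^2}\Big)\chi=0 .
\end{equation}
The norm of $L^2(\mu\,dx)$ is $\|\cdot\|_\mu$. The parameter $q$ is
always small. Except in Section \ref{sec:proof}, the constants in
$\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $b$ but not on $q$.

\subsection{Evolution formulae for the amplitude and the phase}

If $u=Ue^W$ solves \eqref{eq} and $W=a+i\phi$, then
\begin{equation}\label{eqW}
\partial_tW=(1+ib)\big(\Delta W+2H\cdot\nabla W+\nabla W\cdot\nabla W
-(1+iq)f^2(e^{2a}-1)\big),
\end{equation}
where the dot is complex bilinear. The linearization of \eqref{eq}
at $U$ is $\A=(1+ib)\LL$, with
\[
\LL w=\Delta w+(1-f^2)w+iq(1-k^2-f^2)w-2(1+iq)\re(\bar Uw)\,U .
\]
We denote by $\LL_0$ the same operator for $q=k=0$ and $U=V$, and by
$B$ the multiplication by $(1+ib)^{-1}$.

Write $w=aU+\phi\,U^\perp$. We call $a$ and $\Psi=\phi-qa$ the
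\emph{components} of $w$. By \eqref{eqW}, those of $\LL w$ and $Bw$
are
\begin{align}
(\LL w)_a&=\Delta_fa-2f^2a-2qK\cdot\nabla a-2K\cdot\nabla\Ps, \label{La}\\
(\LL w)_\Psi&=\Delta_\mu\Psi+\frac{2q}{r^2}\partial_\theta\Psi
+2(1+q^2)K\cdot\nabla a,\label{LPsi}\\
(Bw)_a&=O(|a|+|\Psi|),\qquad (Bw)_\Psi=\beta\Psi+O(|a|),\qquad
\beta=\frac{1-bq}{1+b^2}.\label{Bcomp}
\end{align}

The operator $\A$ is only real linear. In Sections 3 to 5 we work
with its complexification: $w$ is $\C^2$-valued, and $a$ and $\Psi$
are complex in \eqref{La}--\eqref{Bcomp}. We say that $w$ is \emph{in
mode $m$} if its components are radial functions times
$e^{im\theta}$. Each mode is invariant under $\A$. The symmetries of
\eqref{eq} give three elements of the kernel: $U^\perp$ in mode $0$,
the function $w_0=\partial_1U+i\partial_2U$ in mode $1$, for which
\begin{equation}\label{w0}
a_0=\frac{f'}f\,e^{i\theta},\qquad
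\Psi_0=\Big(v+\frac ir-q\frac{f'}f\Big)e^{i\theta},
\end{equation}
and $\overline{w_0}$ in mode $-1$.

These formulae indicate why the spiral should be stable. Formula
\eqref{LPsi} has no term of order zero, and its main part is
symmetric for the weight $\mu$. An energy estimate will then leave
only one danger, a spontaneous motion of the core proportional to
$e^{\lambda t}$. Such a motion drags the phase up to the distance
$R=\min(|\lambda|^{-1/2},L)$. When $q=0$, it is opposed by the usual
friction coefficient $\log R$ of a vortex. When $q>0$, this
coefficient becomes
\[
\int_1^R r^{2iq}\,\frac{dr}r=\frac{R^{2iq}-1}{2iq}
\]
(compare with the mobilities computed formally in \cite{ACW}). Its
first zero after $R=1$ is at $q\log R=\pi$, whereas $q\log L$ is
close to $\pi/2$. So the friction never vanishes. Lemma
\ref{lem:friction} is the rigorous form of this remark.

\section{Some results on the profiles}

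\subsection{Estimates for the spiral}

The following is proved in the Appendix, together with Theorem
\ref{thm:exist}.

\begin{prop}\label{prop:profile}
As $q\to0$ we have $U\to V$ in $C^\infty_{\rm loc}$, and
\begin{gather}
q\log L=\frac\pi2+O(q),\qquad f=f_0\,(1+O(q)),\label{P1}\\
|v|\lesssim q\rho^{-3/4},\qquad q|v|\lesssim\rho^{-1},\qquad
|v'|+|v|/r\lesssim q\rho^{-7/4},\label{P2}\\
|1-f|+|f'|\lesssim\rho^{-3/2},\qquad|P-r^{-2}|\lesssim\rho^{-5/2}
\qquad\text{for }r\ge1,\label{P3}\\
\chi\asymp q\big(1+\log(L/r)\big)\ \text{ on }[1,L],\qquad
-\chi'/\chi\asymp1/L\ \text{ on }[L,\infty),\label{P4}\\
\chi\,(rv+i)=ir^{iq}+O\big(q+r^{-1/2}+r/L\big)\qquad\text{on }[1,L].
\label{P5}
\end{gather}
Moreover, for all $j\ge0$ and $r\ge1$,
\begin{equation}\label{P6}
\big|\partial_r^j(f^2-1+k^2)\big|+\big|\partial_r^j(v+k)\big|
\le C(j,q)\,r^{-1-j}.
\end{equation}
\end{prop}

In particular,
\begin{equation}\label{divK}
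|K|\lesssim\rho^{-3/4}\ \ (r\ge1),\qquad
|\dv(\mu K)|\lesssim q\mu\rho^{-7/4},\qquad
\chi|w_0|\lesssim\rho^{-1}e^{-r/(CL)},
\end{equation}
with $C$ independent of $q$. We will use two Hardy inequalities.

\begin{lemme}\label{lem:hardy}
\emph{(i)} For any function $g$,
\[
\int_{r\ge2}\chi^2\frac{|g|^2}{\rho^2}\lesssim
\int_{r\ge2}\chi^2|\nabla g|^2
+\int_{2\le r\le2L}\chi^2\frac{|g|^2}{\rho^2}.
\]
The last term may be omitted if $g$ has zero mean on every circle
$\partial B(r)$.

\emph{(ii)} If $g$ is radial and $\int\mu g=0$, then
$\|\rho^{-7/4}g\|_\mu\lesssim q^{-1}\|g'\|_\mu$.
\end{lemme}

\begin{proof}
By \eqref{P4}, $\chi$ decays exponentially on the scale $L$ beyond
$r=L$. Hence
\begin{equation}\label{poinc}
\int_L^\infty\chi^2|g|^2r\,dr\lesssim
L^2\int_L^\infty\chi^2|g'|^2r\,dr\qquad\text{if }g(L)=0.
\end{equation}
With a cut-off this gives (i). In the zero mean case, the last term
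in (i) is bounded by the angular part of the gradient.

For (ii), let $g_1=g-g(L)$. By \eqref{P4},
$\int_1^L(r\mu)^{-1}dr\lesssim q^{-2}$, so that
$|g_1|\lesssim q^{-1}\|g'\|_\mu$ on $[1,L]$. On $[0,1]$ we have
$\mu\asymp r^2$ and we use Poincar\'e's inequality in the unit ball
of $\R^4$. On $[L,\infty)$ we use \eqref{poinc}. Since
$\|1\|_\mu\asymp qL$ and $\|\rho^{-7/4}\|_\mu\lesssim1$, we obtain
\[
\|\rho^{-7/4}g_1\|_\mu+\|g_1\|_\mu/\|1\|_\mu\lesssim
q^{-1}\|g'\|_\mu .
\]
The second term bounds $|g(L)|$ because $\int\mu g=0$, and (ii)
follows.
\end{proof}

\subsection{Nondegeneracy of the vortex $V$}

We recall that $f_0'>0$ on $[0,\infty)$, and that
$1-f_0=O(r^{-2})$ and $f_0'=O(r^{-3})$ at infinity \cite{CEQ}. The
quadratic form of $-\LL_0$ is
\[
\Q_0(w)=\int|\nabla w|^2-(1-f_0^2)|w|^2+2|V\cdot w|^2 .
\]

\begin{thm}[del Pino, Felmer, Kowalczyk \cite{DFK}]\label{thm:DFK}
If each of the three terms in $\Q_0(w)$ is finite, then
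$\Q_0(w)\ge0$. Equality holds only if $w$ is a linear combination of
$\partial_1V$ and $\partial_2V$.
\end{thm}

We remove the translations by the orthogonality condition
\begin{equation}\label{orth}
\int_{B(1)}w\cdot\partial_1V=\int_{B(1)}w\cdot\partial_2V=0.
\end{equation}
It is automatic in the modes $m\neq\pm1$. In mode $1$ it is a single
linear condition, which $w_0$ does not satisfy when $q$ is small. We
also need the following classical variant of nondegeneracy.

\begin{lemme}\label{lem:liouville}
If $z$ is a smooth solution of $\LL_0z=0$ in mode $1$, with at most
polynomial growth, and if $z$ satisfies \eqref{orth}, then $z=0$.
\end{lemme}

\begin{proof}
Write the components of $z$ as $a=g_1e^{i\theta}f_0'/f_0$ and
$\Psi=ig_2e^{i\theta}/r$. The functions $g_1,g_2$ are smooth on
$[0,\infty)$, and \eqref{La}--\eqref{LPsi} with $q=0$ read
\[
(rf_0'^2g_1')'=\frac{2f_0f_0'}{r^2}(g_1-g_2)=-(r^{-1}f_0^2g_2')'.
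\]
We may take $g_1,g_2$ real. Both fluxes vanish at $r=0$, so
$F:=rf_0'^2g_1'=-r^{-1}f_0^2g_2'$. With $d=g_1-g_2$ we get
\[
(Fd)'=\frac{2f_0f_0'}{r^2}d^2
+\Big(\frac1{rf_0'^2}+\frac r{f_0^2}\Big)F^2
\ge2\Big(\frac{2f_0}{r^3f_0'}\Big)^{1/2}|Fd| .
\]
Thus $Fd$ either vanishes identically or grows exponentially. The
second case is excluded, so $F=d=0$ and $g_1=g_2$ is constant. This
constant is zero by \eqref{orth}.
\end{proof}

\section{Coercivity}\label{sec:coer}

Let $X=L^2(\chi^2dx)$, and let $X^1$ and $X^2$ be the Sobolev spaces
with the same weight. Note that $L^\infty\subset X$. Exponential
weights of this kind are a basic tool in \cite{SS}. The operator
$\A$, with domain $X^2$, is a lower order perturbation of
$(1+ib)\Delta$ and generates an analytic semigroup on $X$.

The components of a smooth $w$ may be singular at the origin. So we
fix a smooth radial $\eta$, equal to $0$ on $B(1)$ and to $1$ outside
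$B(2)$, and we equip $X$ with the equivalent Hilbert norm
\[
\|w\|^2=\langle w,w\rangle=\int\mu\big(|a|^2+|\phi-q\eta a|^2\big).
\]
The integrand is $\chi^2|w|^2$ on $B(1)$, and
$\mu(|a|^2+|\Psi|^2)$ outside $B(2)$. We also set
\[
\|w\|_E^2=\int_{B(2)}|\nabla w|^2+\int\chi^2\frac{|w|^2}{\rho^2}
+\int_{r\ge2}\chi^2\big(|\nabla\Psi|^2+|\nabla a|^2+|a|^2\big).
\]
For fixed $q$, this norm is equivalent to that of $X^1$.

\begin{prop}\label{prop:coer}
There exists $\lambda_0>0$ such that the following holds for all
small $q$, whenever $\re\lambda\ge0$ and $|\lambda|\le\lambda_0$.

\emph{(i)} If $w\in X^2$ has no part in mode $0$ and satisfies
\eqref{orth}, then
\[
\|w\|_E^2\lesssim|\langle(\lambda B-\LL)w,w\rangle| .
\]

\emph{(ii)} The operator $\lambda-\A:X^2\to X$ is Fredholm of index
zero.
\end{prop}

\begin{proof}
Let $\Q(w)=-\langle\LL w,w\rangle$ and fix a large $r_0$,
independent of $q$. We integrate by parts in
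\eqref{La}--\eqref{LPsi}. In the term
$\mu K\cdot\nabla a\,\bar\Psi$ we move the derivative off $a$. By
\eqref{P2} and \eqref{divK}, this gives
\begin{equation}\label{form}
\begin{split}
\Q(w)=\Q_{\rm in}(w)&+\int_{r\ge r_0}\mu\Big(|\nabla\Psi|^2
+|\nabla a|^2+2f^2|a|^2
+\frac4{r^2}\re(\bar a\,\partial_\theta\Psi)\Big)\\
&+O(q)\|w\|_E^2 .
\end{split}
\end{equation}
Here $\Q_{\rm in}$ is the integral over $B(r_0)$ of a quadratic form
in $(w,\nabla w)$. Its coefficients converge uniformly as $q\to0$,
and the limiting principal part is $|\nabla w|^2$. For $q=0$,
\eqref{form} is another expression of $\Q_0$.

For $r_0$ large, the integrand in \eqref{form} is uniformly positive
definite in $(\nabla\Psi,\nabla a,a)$. Lemma \ref{lem:hardy}(i)
therefore yields
\begin{equation}\label{gard}
\re\Q(w)+C\int_{B(2L)}\chi^2\frac{|w|^2}{\rho^2}\gtrsim\|w\|_E^2
\end{equation}
for all $w$, and
\begin{equation}\label{gard2}
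\re\Q(w)+C\int_{B(r_0)}|w|^2\gtrsim\|w\|_E^2
\end{equation}
if $w$ has no part in mode $0$. Also $|\Q(w)|\lesssim\|w\|_E^2$.

We claim that $\re\Q(w)\gtrsim\|w\|_E^2$ for $w$ as in (i).
Otherwise there are $q_n\to0$ and such functions $w_n$ with
$\|w_n\|_E=1$ and $\limsup\re\Q(w_n)\le0$. A subsequence converges
weakly in $H^1_{\rm loc}$ to some $w$, which satisfies \eqref{orth}
and is nonzero by \eqref{gard2}. By lower semicontinuity in
$\|\cdot\|_E$ and in \eqref{form}, the three terms of $\Q_0(w)$ are
finite and $\Q_0(w)\le0$. This contradicts Theorem \ref{thm:DFK}.

Thus $\Q(w)$ lies in a fixed sector of half-angle less than $\pi/2$
around the positive axis. Let $S^2=\int_{r\ge2}\mu|\Psi|^2$. Since
$\re\lambda\ge0$,
\[
|\Q(w)+\lambda\beta S^2|\gtrsim\|w\|_E^2+|\lambda|S^2 .
\]
By \eqref{Bcomp},
\[
|\lambda|\,\big|\langle Bw,w\rangle-\beta S^2\big|
\lesssim|\lambda|\,\|w\|_E(\|w\|_E+S)
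\lesssim|\lambda|^{1/2}\big(\|w\|_E^2+|\lambda|S^2\big).
\]
This proves (i) for $\lambda_0$ small.

By \eqref{gard}, the same argument applies to every $w$ once the
integral in \eqref{gard} is added to $\Q$. That integral is a
compact form on $X^1$. By the Lax-Milgram theorem, $\lambda B-\LL$
is then a compact perturbation of an isomorphism from $X^1$ to its
dual. Elliptic regularity gives (ii).
\end{proof}

\section{Spectral stability}\label{sec:spec}

\begin{thm}\label{thm:spec}
For each $b$ and all small $q>0$, the only point of the spectrum of
$\A$ on $X$ with $\re\lambda\ge0$ is $\lambda=0$. It is an isolated
semisimple eigenvalue, with eigenspace spanned by $U^\perp$,
$\partial_1U$ and $\partial_2U$. Consequently, if $\Pi$ is the
associated spectral projection, $e^{t\A}-\Pi$ decays exponentially
in the operator norm of $X$.
\end{thm}

We first treat the values of $\lambda$ which stay away from zero.

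\begin{lemme}\label{lem:large}
Let $\lambda_1>0$. If $q$ is small enough, $\lambda-\A$ is
invertible whenever $\re\lambda\ge0$ and $|\lambda|\ge\lambda_1$.
\end{lemme}

\begin{proof}
The operator $\LL_0$ is self-adjoint and nonpositive on $L^2$, and
the symmetric part of $B$ is $(1+b^2)^{-1}$. Hence
$B-\lambda^{-1}\LL_0$ and its adjoint have numerical range in
$\{\re\zeta\ge(1+b^2)^{-1}\}$. It follows that
$(\lambda B-\LL_0)^{-1}$ is bounded from $L^2$ to $H^2$, uniformly
for the $\lambda$ considered. The map
$w\mapsto\chi e^{-i\psi}w$, where $e^{-i\psi}$ acts as a rotation of
$\R^2$, sends $X$ onto $L^2$. By \eqref{P1} and \eqref{P2}, it
conjugates $\LL$ to an operator which differs from $\LL_0$ by a
first order operator with coefficients $O(q)$.
\end{proof}

The next two lemmas deal with the modes which contain the kernel.
They exclude small eigenvalues and Jordan blocks at the same time.

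\begin{lemme}\label{lem:radial}
Let $q$ and $|\lambda|$ be small, with $\re\lambda\ge0$. Let
$z\in X^2$ be in mode $0$, with components $(a,\Psi)$ such that
$\int\mu\Psi=0$. If $\LL z=B(\lambda z+hU^\perp)$ with $h\in\C$,
then $z=0$ and $h=0$.
\end{lemme}

\begin{proof}
In mode $0$ the components of the smooth function $z$ are regular
at the origin. By \eqref{P2}, \eqref{divK} and Lemma
\ref{lem:hardy}(ii), an integration by parts gives
\[
\Big|\int\mu K\cdot\nabla a\Big|\lesssim q\|a\|_\mu,\qquad
\Big|\int\mu K\cdot\nabla a\,\bar\Psi\Big|
\lesssim\|a\|_\mu\|\Psi'\|_\mu .
\]
We integrate the $\Psi$-component of the equation against $\mu$ and
against $\mu\bar\Psi$. Using $\|1\|_\mu\gtrsim1$ and
$\re\lambda\ge0$, we find
\begin{gather*}
|h|\,\|1\|_\mu\lesssim(|\lambda|+q)\|a\|_\mu,\\
\|\Psi'\|_\mu^2+|\lambda|\|\Psi\|_\mu^2
\lesssim\|a\|_\mu\big(\|\Psi'\|_\mu+|\lambda|\|\Psi\|_\mu\big).
\end{gather*}
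Hence $\|\Psi'\|_\mu+|\lambda|^{1/2}\|\Psi\|_\mu\lesssim\|a\|_\mu$.
Next we integrate the $a$-component against $\mu\bar a$. Since
$|v|\lesssim q$ and $\|a\|_\mu\lesssim\|a'\|_\mu+\|fa\|_\mu$, we get
\[
\|a\|_\mu\lesssim q\|\Psi'\|_\mu+|\lambda|\|\Psi\|_\mu
+|h|\,\|1\|_\mu\lesssim(q+|\lambda|^{1/2})\|a\|_\mu .
\]
So $a=0$, and then $h=0$ and $\Psi=0$.
\end{proof}

\begin{lemme}\label{lem:friction}
For each $C_0$ there exists $R_0$ with the following property. Let
$R_0\le R\le L$, $|\lambda|\le R^{-2}$ and $h\in\C$. Let $z$ be in
mode $1$ and satisfy \eqref{orth} and
\[
\LL z=B(\lambda z+hw_0)\quad\text{in }B(R),\qquad
\|z\|_E\le C_0|h|R .
\]
Then $h=0$, and therefore $z=0$.
\end{lemme}

\begin{proof}
Note that $q$ is small when $R_0$ is large, by \eqref{P1}. Let
$N(s)$ be the norm $\|z\|_E$ with all integrals restricted to
$B(s)$, and set
\[
M=|h|+\sup_{s\ge2}s^{-5/4}N(s).
\]

\noindent\emph{Step 1: an ordinary differential equation.} Write the
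components of $z$ as $a(r)e^{i\theta}$ and $\Psi(r)e^{i\theta}$, and
set $\Xi=\chi\Psi$ and $\nu=1-iq$. By \eqref{profile}, we have
$\chi\Delta_\mu\chi^{-1}=\Delta_f+q^2P-L^{-2}$. Hence the
$\Psi$-component of the equation reads, on $[2,R]$,
\begin{equation}\label{ode}
\Xi''+\frac{\Xi'}r-\frac{\nu^2}{r^2}\Xi
=i\beta h\,r^{-\nu}+G_0+\frac1r(rG_1)',
\end{equation}
where $G_1=-2(1+q^2)\chi va$. By \eqref{Bcomp}, \eqref{w0},
\eqref{P2}, \eqref{P3} and \eqref{P5},
\[
|G_0|+\frac{|G_1|}r\lesssim
r^{-3/2}\Big(|\Xi'|+\frac{|\Xi|}r+\chi|a|\Big)+\frac{|\Xi|}{R^2}
+\frac{|h|}r\Big(q+r^{-1/2}+\frac rL\Big).
\]
The Cauchy-Schwarz inequality gives
\begin{equation}\label{cs}
\int_s^{2s}\Big(|\Xi'|+\frac{|\Xi|}r+\chi|a|\Big)dr\lesssim N(2s).
\end{equation}
We sum over dyadic $s$. We use $N(2s)\lesssim Ms^{5/4}$ for the
first term, $N(2s)\le C_0|h|R$ for the second one, and
$q\log R\lesssim1$ for the third one. This yields
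\[
\int_2^R\Big(|G_0|+\frac{|G_1|}r\Big)dr\lesssim M .
\]
Now let $Y_\pm=r^{1\pm\nu}(\Xi'-G_1)\mp\nu r^{\pm\nu}\Xi$. By
\eqref{ode},
\[
Y_\pm'=r^{1\pm\nu}(i\beta h\,r^{-\nu}+G_0)\mp\nu r^{\pm\nu}G_1,
\]
and by \eqref{cs} we have $|Y_\pm|\lesssim M$ at some point of
$[2,4]$. Therefore, on $[2,R]$,
\begin{equation}\label{wronsk}
Y_-(r)=i\beta h\int_2^rs^{2iq}\,\frac{ds}s+O(M),\qquad
|Y_+(r)|\lesssim Mr^2 .
\end{equation}

\noindent\emph{Step 2: $N(s)\lesssim Ms\log s$ for all $s\ge2$.} Let
$4\le s\le R/4$. We integrate the $a$-component of the equation
against $\zeta^2\mu\bar ae^{-i\theta}$, where $\zeta$ is a cut-off
equal to $1$ on $[s,2s]$ and supported in $[s/2,4s]$. Since
$|K|\lesssim s^{-3/4}$ and $|\lambda|\le s^{-2}$ there, we obtain
\[
\Big(\int_{s\le r\le2s}\chi^2(|a'|^2+|a|^2)\Big)^{1/2}
\lesssim s^{-3/4}N(4s)+|h|\lesssim Ms^{1/2}.
\]
On the other hand, \eqref{wronsk} gives
$|\Xi|/r+|\Xi'-G_1|\lesssim M\log r$. So the annulus
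$\{s\le r\le2s\}$ contributes $O(Ms\log s)$ to $N$. Summing, we get
the claim for $s\le R/4$. For larger $s$ it follows from
$N(s)\le C_0|h|R$.

\medskip
\noindent\emph{Step 3: $M\lesssim|h|$ if $R_0$ is large.} Otherwise
there is a sequence with $R_n\to\infty$, $M_n=1$ and $h_n\to0$. Then
$q_n\to0$ and $\lambda_n\to0$. By Step 2, the supremum in $M_n$ is
attained at bounded $s$. By elliptic regularity, a subsequence of
$z_n$ converges in $H^1_{\rm loc}$ to a nonzero solution of
$\LL_0z=0$. It is in mode $1$, has polynomial growth and satisfies
\eqref{orth}. This contradicts Lemma \ref{lem:liouville}.

\medskip
\noindent\emph{Step 4: conclusion.} By \eqref{cs}, there is
$r\in[R/2,R]$ such that $|Y_-(r)|\lesssim N(R)/R\lesssim|h|$. Then
\eqref{wronsk} and Step 3 give
\[
|h|\,\frac{|\sin(q\log(r/2))|}q\lesssim|h| .
\]
By \eqref{P1}, $q\log(r/2)\le\pi/2+O(q)$. Hence
$|h|\log R\lesssim|h|$, and $h=0$ if $R_0$ is large.
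\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
Let $\lambda_1\le\lambda_0$ be small and independent of $q$. By
Lemma \ref{lem:large} we may assume $\re\lambda\ge0$ and
$|\lambda|\le\lambda_1$. By Proposition \ref{prop:coer}(ii) it
suffices to study, in each mode, the eigenfunctions and the Jordan
chains at $\lambda=0$. There are none for $|m|\ge2$, by Proposition
\ref{prop:coer}(i).

In mode $0$, write an eigenfunction as $z+\alpha U^\perp$, with $z$
as in Lemma \ref{lem:radial}. That lemma, with $h=\lambda\alpha$,
gives $z=0$ and $\lambda=0$. With $\lambda=0$ and $h=1$, it shows
that $U^\perp$ is not in the range of $\A$.

In mode $1$, let $\A w=\lambda w$, and assume first that
$|\lambda|\le L^{-2}$. Write $w=z+\alpha w_0$, where $z$ satisfies
\eqref{orth}. Then $(\lambda B-\LL)z=-hBw_0$ with $h=\lambda\alpha$.
Proposition \ref{prop:coer}(i) and \eqref{divK} give
\[
\|z\|_E\lesssim|h|\,\|\rho w_0\|\lesssim|h|L .
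\]
Lemma \ref{lem:friction} with $R=L$ yields $z=0$ and
$\lambda\alpha=0$. The same argument with $\lambda=0$ and $h=1$
shows that $w_0$ is not in the range of $\A$.

Assume next that $|\lambda|>L^{-2}$ and set $R=|\lambda|^{-1/2}$. Let
$\zeta$ be a radial cut-off equal to $1$ on $B(R)$ and supported in
$B(2R)$. Write $w=z+\alpha\zeta w_0$, where $z$ satisfies
\eqref{orth}, and set $h=\lambda\alpha$. Then
\[
(\lambda B-\LL)z=-hB\zeta w_0+\alpha[\LL,\zeta]w_0 .
\]
By \eqref{divK}, $|\langle B\zeta w_0,z\rangle|\lesssim R\|z\|_E$.
We compute the commutator from \eqref{La}--\eqref{LPsi}, and we
integrate by parts so that no derivative falls on $w_0$. On the
support of $\nabla\zeta$ we have $\chi|w_0|\lesssim R^{-1}$ and
$|va_0|\lesssim R^{-2}$. This gives
$|\langle[\LL,\zeta]w_0,z\rangle|\lesssim R^{-1}\|z\|_E$. Since
$|\alpha|=|h|R^2$, Proposition \ref{prop:coer}(i) gives
$\|z\|_E\lesssim|h|R$. If $\lambda_1\le R_0^{-2}$, Lemma
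\ref{lem:friction} yields $w=0$.

Mode $-1$ is conjugate to mode $1$. Finally, $0$ is isolated by the
analytic Fredholm theorem, and the decay of $e^{t\A}-\Pi$ follows
because the semigroup is analytic.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We now fix a small $q$ and return to real $a$ and $\phi$. Constants
may depend on $q$. By standard parabolic theory, for every $t_*$ and
for $\eps$ small the solution exists on $[0,t_*]$, and
\begin{equation}\label{local}
\begin{split}
\|u(t)-U\|_{L^\infty}&\le C(t_*)\eps\quad(0\le t\le t_*),\\
\|u(t)-U\|_{C^j}&\le C(j,t_*)\eps\quad(1\le t\le t_*).
\end{split}
\end{equation}
The solution can be continued as long as it is bounded. Let
$\Lambda$ be a large constant, to be chosen later, and let
$[0,T^*)$ be the maximal interval on which
\begin{equation}\label{boot}
\|u(t)-U\|_{L^\infty}\le\Lambda\eps .
\end{equation}
In what follows $t<T^*$, the number $\eps$ is small depending on
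$\Lambda$, and all other constants are independent of $\Lambda$ and
$\eps$. For $p=(\gamma,\xi)$ we write $U_p=e^{i\gamma}U(\cdot-\xi)$.

We first derive decay in the weighted norm from smallness in the
unweighted one, as in the two-norm method of Pego and Weinstein
\cite{PW}.

\begin{lemme}\label{lem:cone}
There are $T,\delta>0$ and $\sigma\in(0,1)$, and parameters $p_n$
with $p_0=0$ and $|p_{n+1}-p_n|\le C\eps2^{-n}$, such that for
$t\ge1$, $n=\lfloor t/T\rfloor$ and all $j$
\begin{equation}\label{cone}
|\nabla^j(u(t)-U_{p_n})|\le C_j\,\eps\,e^{-\delta t}\qquad
\text{in }B(3\sigma t).
\end{equation}
\end{lemme}

\begin{proof}
By Theorem \ref{thm:spec} we can fix $T\ge1$ with
$\|e^{T\A}-\Pi\|\le1/4$. Suppose that $p_n=O(\eps)$ is given. Set
$z=u-U_{p_n}$ and $e_n=\|z(nT)\|$. Since $U_{p_n}$ is stationary,
$\partial_tz=\A z+Sz$, where the matrix $S(t,x)$ is bounded by
$C\Lambda\eps$ in view of \eqref{boot}. Hence
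\[
\|z((n+1)T)-\Pi z(nT)\|\le(1/4+C\Lambda\eps)\,e_n .
\]
Define $p_{n+1}$ by $D_pU_p|_{p=0}(p_{n+1}-p_n)=\Pi z(nT)$. The map
$p\mapsto U_p$ is smooth with values in $L^\infty\subset X$.
Therefore $|p_{n+1}-p_n|\le Ce_n$ and
$e_{n+1}\le(1/4+C\Lambda\eps)e_n\le e_n/2$. As $e_0\le C\eps$, the
induction closes, and $\|z(t)\|\le C\eps2^{-n}$ for $|t-nT|\le T$.
Since $\chi\ge e^{-Cr}$, interior parabolic estimates for $z$ give
\eqref{cone} when $\sigma$ and $\delta$ are small.
\end{proof}

We turn to the region outside the cone. For $r\ge1$ let
$W=a+i\phi=\log(u/U)$, so that $|W|\le C\Lambda\eps$. By \eqref{P6},
\begin{equation}\label{H}
|\nabla^j(H+ike_r)|+|\nabla^j(f^2-1+k^2)|\le C_jr^{-1-j},\qquad
e_r=x/r.
\end{equation}
We have $\log(U_p/U)=i\gamma-\int_0^1\xi\cdot H(x-s\xi)\,ds$. Thus,
for $t\ge t_1:=1/\sigma$, Lemma \ref{lem:cone} yields
\begin{equation}\label{edge}
|\nabla^jW|+t|\nabla^ja|\le C_j\,\eps\,t^{-j}\qquad
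\text{for }\sigma t\le r\le3\sigma t .
\end{equation}

Set $\D W=(\nabla W,\re W)$. For a unit vector $e$, the
linearization of \eqref{eqW} at infinity in the direction $e$ is
\[
\A_eW=(1+ib)\big(\Delta W-2ik\,e\cdot\nabla W
-2(1+iq)(1-k^2)\re W\big).
\]

\begin{lemme}\label{lem:kernel}
There is $c_g\in\R$ such that, for all $s>0$ and $j\ge0$, the
convolution kernel of $\nabla^j\D e^{s\A_e}$ at the point $y$ is
bounded by
\[
C_j\,s^{-(j+3)/2}\Big(1+\frac{|y-sc_ge|}{\sqrt s}\Big)^{-4}.
\]
\end{lemme}

\begin{proof}
Let $\mathsf A(\omega)$, $\omega\in\R^2$, be the symbol of $\A_e$
acting on $(a,\phi)$. For $q=k=0$ its trace is $-2-2|\omega|^2$ and
its determinant is $(1+b^2)|\omega|^2(2+|\omega|^2)$. Its
eigenvalues thus have negative real part for $\omega\ne0$. Near
$\omega=0$, one of them is close to $-2$ and the other is
$-(1+b^2)|\omega|^2+O(|\omega|^4)$. For all $q$ and $k$ the system
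is real and parabolic, and $(0,1)$ spans the kernel of
$\mathsf A(0)$.

By perturbation, for small $q$ and $k$ the slow eigenvalue is
analytic near $\omega=0$. It has the form
$-ic_g\,e\cdot\omega+O(|\omega|^2)$ with $c_g$ real, and its real
part is at most $-|\omega|^2/2$. The $a$-component of its
eigenvector is $O(|\omega|)$. The rest of the spectrum lies in
$\{\re\lambda\le-(1+|\omega|^2)/C\}$. Let $m_s(\omega)$ be the
symbol of $\nabla^j\D e^{s\A_e}$ multiplied by
$e^{isc_ge\cdot\omega}$. These facts show that
$s^{(j+1)/2}m_s(\omega/\sqrt s)$ is bounded in the Schwartz class,
uniformly in $s>0$. The lemma follows by Fourier inversion.
\end{proof}

\begin{lemme}\label{lem:decay}
For $t\ge t_1$, $r\ge2\sigma t$ and $0\le j\le3$, we have
\[
|\nabla^j\D W|\le C\Lambda\eps\,t^{-(j+1)/2}.
\]
\end{lemme}

\begin{proof}
Let $\tilde W=\eta(r/\sigma t)W$, with $\eta$ as in Section
\ref{sec:coer}, and
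\[
M(t)=\max_{0\le j\le3}\ \sup_{t_1\le t'\le t}
(t')^{(j+1)/2}\|\nabla^j\D\tilde W(t')\|_{L^\infty}.
\]
This function is continuous, and $M(2t_1)\le C\eps$ by
\eqref{local}. By \eqref{edge}, $\tilde W$ solves \eqref{eqW} up to
a source whose derivatives of order $j$ are $O(\eps t^{-1-j})$.

Let $t\ge2t_1$ be such that $M=M(t)\le1$. Let $|x_0|\ge\sigma t$ and
$e=x_0/|x_0|$. Let $\tau=\kappa t$, where $\kappa\le1/2$ and
$\kappa|c_g|\le\sigma/2$. On the time interval $[t-\tau,t]$ we write
\[
\partial_t\tilde W=\A_e\tilde W+F .
\]
For $0<s\le\tau$, the point $x_s=x_0-sc_ge$ is a positive multiple
of $e$ and $|x_s|\ge\sigma t/2$. So by \eqref{H}, on the support of
$\tilde W(t-s)$,
\[
|H+ike|+|f^2-1+k^2|\le C\,\frac{1+|x-x_s|}t
\le\frac C{\sqrt t}\Big(1+\frac{|x-x_s|}{\sqrt s}\Big).
\]
The derivatives of order $j\ge1$ of these coefficients are
$O(t^{-j})$. The nonlinear terms of \eqref{eqW} are at least
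quadratic in $\D W$. Therefore, for $j\le3$,
\[
|\nabla^jF(t-s,x)|\le C(M+\eps)\,t^{-(j+2)/2}
\Big(1+\frac{|x-x_s|}{\sqrt s}\Big).
\]
We apply Duhamel's formula on $[t-\tau,t]$. In the integral term we
let $\nabla^j$ act on $F$ and $\D$ on the kernel. Lemma
\ref{lem:kernel} gives
\[
|\nabla^j\D\tilde W(t,x_0)|\le C\Lambda\eps\,\tau^{-(j+1)/2}
+C(M+\eps)\,t^{-(j+2)/2}\sqrt\tau .
\]
Hence $M\le C\kappa^{-2}\Lambda\eps+C\sqrt\kappa\,M$. We fix
$\kappa$ small, and obtain $M\le C\Lambda\eps$ by continuity.
\end{proof}

It remains to bound the phase itself. Let $\Theta=\phi-ca$.

\begin{lemme}\label{lem:scalar}
For $t\ge2t_1$ and $r\ge2\sigma t$ we have
\[
\big|\partial_t\Theta-(1+bc)\Delta\Theta+d_0\,\partial_r^2\Theta
-Z\cdot\nabla\Theta\big|\le C\Lambda\eps\,t^{-3/2},
\]
where $Z(t,x)$ is a bounded vector field and
$d_0=\dfrac{2k^2(1+c^2)}{(1-bq)(1-k^2)}$.
\end{lemme}

\begin{proof}
We have $W=(1+ic)a+i\Theta$. Set
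$\mathcal N=\Delta W+2H\cdot\nabla W+\nabla W\cdot\nabla W$. Since
$(1+ib)(1+iq)=(1-bq)(1+ic)$, equation \eqref{eqW} is equivalent to
\begin{equation}\label{Theta}
\begin{split}
\partial_t\Theta&=\im\big((1-ic)(1+ib)\mathcal N\big),\\
\partial_ta&=\re\big((1+ib)\mathcal N\big)-(1-bq)f^2(e^{2a}-1).
\end{split}
\end{equation}
Denote by $O_n$ any quantity bounded by $C\Lambda\eps t^{-n/2}$
whose gradient is bounded by $C\Lambda\eps t^{-(n+1)/2}$. Lemma
\ref{lem:decay} and \eqref{H} give
\begin{equation}\label{N}
\mathcal N=i\Delta\Theta+(2iH-\nabla\Theta)\cdot\nabla\Theta
-2ik(1+ic)\,\partial_ra+O_3 .
\end{equation}
They also give $\mathcal N=2k\,\partial_r\Theta+O_2$ and
$\partial_r\mathcal N=O_2$. Let $\alpha=(1-bq)(1-k^2)$ and
$g=a-k\alpha^{-1}\partial_r\Theta$. By \eqref{Theta},
\[
\partial_tg=-2\alpha g+O_2 .
\]
We integrate at fixed $x$ over $[t/2,t]$ and find $g=O_2$. Thus
\[
|\partial_ra-k\alpha^{-1}\partial_r^2\Theta|
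\le C\Lambda\eps\,t^{-3/2}.
\]
It suffices to insert this in \eqref{N}, and \eqref{N} in the
equation for $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} completed]
Since $k$ is small, $d_0<1+bc$ and the operator in Lemma
\ref{lem:scalar} is parabolic. Let $t_2\ge2t_1$. We apply the
maximum principle to the bounded function $\Theta$ on the set
$\{t\ge t_2,\ r\ge2\sigma t\}$. On the parabolic boundary,
$|\Theta|\le C(t_2)\eps$ by \eqref{local} and \eqref{edge}. Using
also Lemma \ref{lem:decay} for $a$, we obtain on this set
\[
|\Theta|+|a|\le C(t_2)\eps+C\Lambda\eps\,t_2^{-1/2}.
\]
Together with \eqref{local} and \eqref{cone}, this gives for all
$t<T^*$
\[
\|u(t)-U\|_{L^\infty}\le C(t_2)\eps+C\Lambda\eps\,t_2^{-1/2}.
\]
We choose $t_2$ so that $Ct_2^{-1/2}\le1/4$, and then
$\Lambda\ge4C(t_2)$. The right-hand side is at most $\Lambda\eps/2$.
Hence $T^*=\infty$ and \eqref{main1} holds.

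The parameters $p_n$ converge exponentially fast to some
$(\gamma,\xi)=O(\eps)$. So \eqref{cone} gives \eqref{main2}, as well
as \eqref{main3} in $B(3\sigma t)$. Outside this disc, \eqref{main3}
follows from \eqref{local}, Lemma \ref{lem:decay} and \eqref{H},
because $|u|=fe^a$ and $j(u)=|u|^2(K+\nabla\phi)$. Finally, by
parabolic regularity $\|u(t)-U\|_{C^1}\le C\eps$ for $t\ge1$. The
only zero of $U$ is nondegenerate, and $|U|$ is bounded below away
from it. So $u(t)$ has exactly one zero, which converges
exponentially fast to $\xi$ by \eqref{main2}.
\end{proof}

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We prove Theorem \ref{thm:exist} and Proposition \ref{prop:profile}
by a fixed point argument on $v$. Set $L_0=e^{\pi/2q}$ and
$\rho_0=\min(1+r,L_0)$. Let $\mathcal K$ be the set of Lipschitz
functions $v$ on $[0,\infty)$ such that
\[
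|v|\le q^{1/2}\rho_0^{-3/4},\qquad|v'|\le q^{1/2}\rho_0^{-7/4}.
\]
It is convex, and compact for locally uniform convergence. Given
$v\in\mathcal K$, we solve the two equations \eqref{profile} in
turn, with $P=1-f^2-v^2$.

\medskip
\noindent\textbf{Step 1: the amplitude.} For $g=f-f_0$, the first
equation reads
\[
\mathcal Tg=-v^2(f_0+g)-3f_0g^2-g^3,\qquad
\mathcal T=-\Delta+r^{-2}-1+3f_0^2 .
\]
For a small constant $\delta_0>0$, the function
$\mathcal T(f_0+\delta_0)=2f_0^3+\delta_0(r^{-2}-1+3f_0^2)$ has a
positive lower bound. By the maximum principle, $\mathcal T$ has a
bounded inverse on $L^\infty(0,\infty)$. By contraction there is a
unique small solution, and $g=O(q)$. Then
$\Delta(ge^{i\theta})=O(q)$ in $\R^2$, so that $g'=O(q)$, $g(0)=0$
and $f=f_0(1+O(q))$.

For large $r$ let $F=(1-v^2-r^{-2})^{1/2}$. Then
\[
\Delta f=f(f+F)(f-F),\qquad f(f+F)\ge1,\qquad
|F'|\lesssim\rho_0^{-5/2}.
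\]
On $\{|r-r_1|\le r_1/2\}$, with $r_1$ large, we compare $f-F(r_1)$
with the barriers $\pm C\rho_0(r_1)^{-5/2}\cosh((r-r_1)/2)$. We
obtain $|f-F|\lesssim\rho_0^{-5/2}$. Using the equation to bound
$f'$, we deduce \eqref{P3} with $\rho_0$ in place of $\rho$.

\medskip
\noindent\textbf{Step 2: the phase.} Consider the self-adjoint
operator $\Delta_f+q^2P$ on the radial functions of $L^2(f^2dx)$.
Its essential spectrum lies below $Cq^2L_0^{-5/2}$. Let
$q_1=20q/21$. We take the test function equal to $1$ on $[0,1]$, to
$\cos(q_1\log r)$ on $[1,L_0^{21/20}]$, and to $0$ beyond. Its
quadratic form equals $\pi^2(q^2-q_1^2)/(2q_1)+O(q^2)\gtrsim q$, and
its squared norm is $O(L_0^{21/10})$. The top of the spectrum is
therefore a simple eigenvalue, which we call $L^{-2}$. Since also
$P\le1$, we have
\[
q^{-1}\le L\le L_0^{11/10}.
\]
Let $\chi>0$ be the eigenfunction with $\chi(0)=1$. Define
$\tilde v=\chi'/(q\chi)$, and define $\vartheta\in(-\pi/2,\pi/2)$ by
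$\tan\vartheta=-rf^2\tilde v$.

On $[0,1]$, integrating the equation gives $\tilde v=O(qr)$. Hence
$\vartheta(1)=O(q)$.

On $[L,\infty)$, the function $y=-f^2\chi'/\chi$ solves
\[
y'=f^{-2}y^2-y/r-L^{-2}f^2(1+O(q^2)).
\]
If $y\ge3/L$ at some point, then $y$ blows up. If $y\le1/(2L)$ at
some point, then $y$ is eventually negative. Both are impossible,
since $\chi$ is positive and square integrable. Thus
$-\chi'/\chi\asymp1/L$ on $[L,\infty)$, and
$\pi/2-\vartheta(L)\asymp q$.

On $[1,L]$ we have
\begin{equation}\label{prufer}
r\vartheta'=q\big(f^{-2}\sin^2\vartheta
+r^2f^2P\cos^2\vartheta\big)
-\frac{r^2f^2}{qL^2}\cos^2\vartheta .
\end{equation}
By Step 1 and the bound $L\le L_0^{11/10}$, both $f^{-2}-1$ and
$r^2f^2P-1$ are $O(1)$ in $L^1([1,L],dr/r)$. We integrate
\eqref{prufer} backwards from $L$. Dropping the last term gives
\[
0<\pi/2-\vartheta\le q\big(\log(L/r)+C\big).
\]
The last term is therefore $O(q)$ in $L^1([1,L],dr/r)$, and
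\[
\pi/2-\vartheta=q\log(L/r)+O(q).
\]
Taking $r=1$, we find $q\log L=\pi/2+O(q)$. In particular
$L\asymp L_0$, $\rho\asymp\rho_0$ and $\vartheta=q\log r+O(q)$.
Moreover $\cos\vartheta\asymp q(1+\log(L/r))$. When $L/r$ is
bounded, the lower bound holds because the right-hand side of
\eqref{prufer} is positive if $\cos\vartheta\le q/2$.

Next, \eqref{prufer} gives
\[
r\Big(\log\frac\chi{\cos\vartheta}\Big)'
=\sin\vartheta\cos\vartheta\Big(q(r^2f^2P-f^{-2})
-\frac{r^2f^2}{qL^2}\Big),
\]
so that $\chi=e^{O(q+r/L)}\cos\vartheta$ on $[1,L]$. This proves
\eqref{P4}, and \eqref{P5} for $\tilde v$.

We have $|\tilde v|\lesssim qr^{-1}\log(2r)$ on $[1,L^{1/2}]$, and
$q|\tilde v|\lesssim\rho^{-1}$ everywhere. Since $L$ is
exponentially large, it follows that
$|\tilde v|\lesssim q\rho^{-3/4}$. The equation
\[
\tilde v'=-\Big(\frac1r+\frac{2f'}f\Big)\tilde v
-q(\tilde v^2+P)+\frac1{qL^2}
\]
then gives the rest of \eqref{P2} for $\tilde v$. Hence
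$\tilde v\in\mathcal K$ for small $q$.

The map $v\mapsto\tilde v$ is continuous on $\mathcal K$, by
compactness and by the uniqueness of $f$ and of the positive
decaying eigenfunction. The Schauder-Tychonoff theorem provides a
fixed point. We set $\psi=\int_0^rv$ and $k=1/(qL)$. Then $U$ is a
bounded stationary solution of \eqref{eq}. By elliptic regularity it
is smooth with bounded derivatives, and $U\to V$ in
$C^\infty_{\rm loc}$ as $q\to0$.

\medskip
\noindent\textbf{Step 3: behaviour at infinity.} The functions
$\alpha=\log f$ and $\varphi=v-q\alpha'$ solve
\begin{equation}\label{system}
\begin{split}
&\alpha''+\alpha'/r+\alpha'^2+1-e^{2\alpha}-v^2-r^{-2}=0,\\
&\varphi'+\varphi/r+2\alpha'v+q(v^2+r^{-2}-\alpha'^2-k^2)=0.
\end{split}
\end{equation}
Let $\alpha_j=\partial_r^j\alpha$ and
$\varphi_j=\partial_r^j\varphi$, which are bounded for $r\ge1$. We
show by induction on $j\ge1$ that $\alpha_j$, $\alpha_j'$ and
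$\varphi_j$ are bounded by $C(j,q)r^{-1-j}$. For $r\ge L^2$ we have
$-v\asymp k$ and $|\alpha'|+1/r\lesssim L^{-3/2}$. Differentiating
\eqref{system} $j$ times, we get there
\begin{align*}
\alpha_j''-2f^2\alpha_j&=O(k)(|\alpha_j'|+|\varphi_j|)+g_1,\\
\varphi_j'-2q|v|\varphi_j&=O(k)|\alpha_j'|
+O(L^{-3/2})|\varphi_j|+g_2 .
\end{align*}
Here $|g_1|+|g_2|\le C(j,q)r^{-1-j}$, directly if $j=1$ and by the
induction hypothesis otherwise.

The first operator has a Green function which decays exponentially
on the scale $1$. The second one is inverted by integration from
infinity, with a kernel which decays exponentially on the scale $L$.
Let $\|\cdot\|_*$ be the supremum norm on $[L^2,\infty)$ with weight
$\min(r+r_j,R)^{1+j}$, where $r_j$ is so large that the weight
varies slowly on the scale $L$. Uniformly in $R$, we obtain
\begin{align*}
\|\alpha_j\|_*+\|\alpha_j'\|_*&\lesssim k\|\varphi_j\|_*+C(j,q),\\
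\|\varphi_j\|_*&\lesssim kL\|\alpha_j'\|_*+C(j,q).
\end{align*}
Since $k^2L=k/q$ is small, these norms are bounded. Letting
$R\to\infty$ completes the induction.

In particular, $f$ and $v$ converge at infinity at the rate $1/r$.
By \eqref{system} and the sign of $v$, the limits are
$\sqrt{1-k^2}$ and $-k$. This proves \eqref{P6}, and concludes the
proofs of Theorem \ref{thm:exist} and Proposition
\ref{prop:profile}. \qed

\end{document}
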